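\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\PP{\mathbf{P}}
\def\DD{\mathcal{D}}
\def\LL{\mathcal{L}}
\def\RR{\mathcal{R}}
\def\chip{\chi_{-3}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\endofremark{\hfill$\triangle$}

\numberwithin{equation}{subsection}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{basicremark}[equation]{Basic Remark}

\title[A short proof of linear independence]{A short proof of the linear independence\\ of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
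We give a short and self-contained proof of the theorem of Calegari, Dimitrov, and Tang that $1$, $\zeta(2)$, and $L(2,\chi_{-3})$ are linearly independent over~$\Q$. From a linear relation we construct rational determinants $\Delta_n$ with $9^{-n^2/4}<|\Delta_n|<10^{-n^2/4}$ for all large~$n$. They come from expanding a solution of Zagier's differential equation at two singular points at once. The proof needs no holonomy bound, no modular form, and no machine computation.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Dirichlet \texorpdfstring{$L$}{L}-value}
Let $\chip$ be the nontrivial Dirichlet character modulo~$3$, and let
\[
L(2,\chip)=\sum_{n=1}^{\infty}\frac{\chip(n)}{n^2}=1-\frac14+\frac1{16}-\frac1{25}+\cdots .
\]
The character is odd and the argument is even, so the classical evaluations of $L$-values in terms of $\pi$ do not apply. The irrationality of this number stayed open for more than four decades after Ap\'ery's work~\cite{Ape79} on $\zeta(3)$. It was settled in 2024 by Calegari, Dimitrov, and Tang, in the following stronger form~\cite[Theorem~A]{CDT24}.

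\begin{ithm}\label{mainA}
The numbers $1$, $\zeta(2)=\pi^2/6$, and $L(2,\chip)$ are linearly independent over~$\Q$. In particular, $L(2,\chip)$ is irrational.
\end{ithm}

The purpose of this paper is to prove Theorem~\ref{mainA} by elementary means. Apart from basic analysis and linear algebra, we use only the prime number theorem and the Frobenius method for a second order differential equation.

\subsection{Comparisons to earlier work}\label{sec:comparisons}
Zagier~\cite{Zag09} studied recurrences of Ap\'ery type whose solutions approximate $\zeta(2)$ and $L(2,\chip)$, following the modular approach of Beukers~\cite{Beu87}. In~\cite[\S~11]{CDT24}, these are combined to turn a linear relation among our three numbers into a single power series. In the coordinate that suits us, it is a function
\[
H(s)=\sum_{n=0}^\infty h_ns^{-n-1},\qquad [1,\ldots,n]^2\,h_n\in\Z,
\]
holomorphic on $\PP^1\smallsetminus[8,9]$. It satisfies a differential equation with singular points $0$, $8$, $9$, $\infty$. The relation is what allows $H$ to have rational coefficients and also to be holomorphic at the singular point $s=0$. We start from the same function, and the task is to show that it cannot exist.

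Calegari, Dimitrov, and Tang do this with an arithmetic holonomy bound, which they prove by concentration of measure and, alternatively, by Arakelov theory. They pass to the modular curve $Y_0(2)$, enlarge $H$ to a list of fourteen functions, and prove that these are linearly independent. A specially designed contour and a numerical integration then bound the length of such a list by a number slightly below~$14$. See~\cite{Lit26} for an exposition and~\cite{CDT25} for a quantitative version. None of these steps is needed here.

The classical test for a function like $H$ is P\'olya's estimate for Hankel determinants~\cite{Pol28}, which Zudilin~\cite{Zud17} developed into an irrationality criterion. Determinants have lately proved much more. Fauzan~\cite{Fau26} used them to show that $\zeta(5)$ is irrational, the point being that a determinant can be far more divisible than its entries suggest. The irrationality of Catalan's constant~\cite{OAI26} and the linear independence of $1,\zeta(3),\zeta(4)$~\cite{Lai26} followed. Our proof belongs to this family, but we know of no earlier proof of Theorem~\ref{mainA} of this kind.\footnote{A general algebraic independence statement for Dirichlet $L$-values, which would contain Theorem~\ref{mainA}, is quoted in~\cite[Appendix~A]{Li26} from recent work on ``arithmetic tensor geometry.'' We have not examined its proof and make no use of it.}

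\begin{basicremark}
The Hankel determinants $\det(h_{i+j})_{i,j<n}$ are not good enough. P\'olya's upper bound for them is $4^{-n^2+o(n^2)}$, and the evident denominator is $e^{3n^2+o(n^2)}$. These determinants take no account of the differential equation, which has a symmetry $s\mapsto72/s$ exchanging $0$ with $\infty$ and preserving $[8,9]$. Because of this symmetry there is a second integral structure, at $s=0$, in the variable $y=s/72$.

We use both structures, by taking the coefficient matrix of a kernel of Christoffel--Darboux type,
\[
K(s,y)=\frac{E_1(s)V_1(y)+E_2(s)V_2(y)+E_3(s)V_3(y)}{s-72y},
\]
at $s=\infty$ and $y=0$. Its $n\times n$ determinants have denominators at most $e^{5n^2/4+o(n^2)}$. Since the numerator has just three terms, the geometric series for $1/(s-72y)$ makes them divisible by about $72^{n^2/6}$. The same mechanism makes them small at the archimedean place.\endofremark
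\end{basicremark}

\begin{remark}[Notation]
We write $d_n=[1,\ldots,n]$ for the least common multiple of $1,\ldots,n$, and put $d_n=1$ for $n\le0$. The prime number theorem says that $\log d_n=n+o(n)$. A power series $\sum_{n\ge0}c_nx^n$ has \emph{type~$k$} if $d_n^kc_n\in\Z$ for all~$n$. Types add under multiplication. They are preserved by substituting for $x$ an integer power series without constant term. On series without constant term, $f\mapsto\int_0f\,dx/x$ raises the type by one. The coefficient of $x^j$ in $f$ is denoted $[x^j]f$, and the $\ell$-adic absolute value is normalized by $|\ell|_\ell=1/\ell$.
\end{remark}

\subsection{The path to Theorem~\ref{mainA}}
Assume that Theorem~\ref{mainA} is false. We may then fix, for the whole paper, integers $a,b,c$ with
\begin{equation}\label{relation}
a+b\,\frac{L(2,\chip)}{2}+c\,\frac{\zeta(2)}{4}=0,\qquad (b,c)\ne(0,0).
\end{equation}
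Implied constants may depend on $a,b,c$. In~\S~\ref{sec:det} we prove a determinant bound, to be used at the places $2$, $3$, and~$\infty$. In~\S~\ref{sec:zagier} we construct~$H$. In~\S~\ref{sec:kernel} we define the kernel and extract from it nonzero determinants~$\Delta_n$. These are bounded from below in~\S~\ref{sec:arith} and from above in~\S~\ref{sec:arch}, and the two bounds are compared in~\S~\ref{sec:proof}.

\section{The determinant bound}\label{sec:det}

\subsection{Sums with geometric decay}
The following lemma is the counting principle behind Laurent's interpolation determinants~\cite{Lau91} and the $p$-adic determinant method~\cite{HB02}.

\begin{lemma}\label{detbound}
Let $|\cdot|$ be the usual absolute value on $\C$ or an $\ell$-adic absolute value on~$\Q$. Let $0<\gamma<1$, and let $T$ be an $n\times n$ matrix with entries
\[
T_{ij}=\sum_{\nu=1}^{m}\sum_{k=0}^{n-1}X_{i,\nu k}\,Z_{\nu k,j},
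\qquad |X_{i,\nu k}|\le\Lambda,\quad |Z_{\nu k,j}|\le\Lambda\gamma^k .
\]
Then $|\det T|\le(mn^2\Lambda^2)^n\,\gamma^{\,n^2/(2m)-n}$.
\end{lemma}

\begin{proof}
The Cauchy--Binet formula writes $\det T$ as a sum over the sets $\Sigma$ of $n$ pairs $(\nu,k)$. The term indexed by $\Sigma$ is a minor of $X$ times a minor of $Z$, so its absolute value is at most $n!^2\Lambda^{2n}\gamma^{\sigma}$, where $\sigma=\sum_{(\nu,k)\in\Sigma}k$. No value of $k$ occurs more than $m$ times in~$\Sigma$. Hence
\[
\sigma\ge\sum_{l=0}^{n-1}\Big\lfloor\frac lm\Big\rfloor\ge\frac{n^2}{2m}-n .
\]
Finally, there are $\binom{mn}{n}$ terms, and $\binom{mn}{n}n!^2\le(mn^2)^n$.
\end{proof}

\section{Zagier's differential equation}\label{sec:zagier}

\subsection{Definitions and local solutions}
Put
\[
p(s)=s(s-8)(s-9),\qquad \DD Y=(pY')'+(s-6)Y,\qquad r(s)=\frac{b}{s-9}+\frac{c}{s-8}.
\]
Note that $r\neq0$. The aim of this section is the following proposition.

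\begin{proposition}\label{UH}\leavevmode
\begin{enumerate}
\item There is a solution of $\DD U=0$, holomorphic on $\C\smallsetminus[8,\infty)$, such that $U(0)=1$ and $U(72y)\in\Z[[y]]$.
\item There is a solution of $\DD H=r$, holomorphic on $\PP^1\smallsetminus[8,9]$, whose expansion at infinity is $H=\sum_{n\ge0}h_ns^{-n-1}$ with $d_n^2h_n\in\Z$.
\end{enumerate}
\end{proposition}

Up to a change of coordinate this is known, by way of modular forms; see~\cite{Zag09} and~\cite[\S~11]{CDT24}. We give a direct proof.

Let $z$ be a local parameter at a point of~$\PP^1$. We say that a multivalued function has \emph{order at least~$e$} there if it is $z^e$ times a polynomial in $\log z$ whose coefficients are holomorphic at $z=0$. If such a function is single-valued, then it is meromorphic, of order at least $e$ in the usual sense.

The singular points $0,8,9,\infty$ of $\DD$ are regular. The exponents are $0,0$ at the finite ones and $1,1$ at infinity. So at each of them the equation $\DD Y=0$ has a basis
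\[
u,\qquad \widetilde u=u\log z+u_1,
\]
where $u$ and $u_1$ are holomorphic at $z=0$, and both vanish there if the point is~$\infty$. In particular, the monodromy group of $\DD$ is generated by unipotent matrices.

\begin{lemma}\label{local}
Let $\lambda\in\C$, and let $Y$ be a solution of $\DD Y=\lambda r$.
\begin{enumerate}
\item Every branch of $Y$ has order at least $0$ at $s=0,8,9$, and order at least $1$ at $s=\infty$.
\item Near $s=0$, every branch is a holomorphic function plus a constant multiple of $u\log s$.
\item If $Y$ is single-valued on $\C\smallsetminus\{0,8,9\}$, then $Y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantity $\omega=p\,(u\widetilde u'-u'\widetilde u)$ is a nonzero constant, and
\[
\omega^{-1}\Big(\widetilde u\int ru\,ds-u\int r\widetilde u\,ds\Big)
\]
is a solution of $\DD Y=r$. The forms $ru\,ds$ and $ru_1\,ds$ have at most simple poles at $z=0$, which proves~(1). At $s=0$ and at $s=\infty$ these forms are holomorphic. At those two points, an integration by parts cancels the logarithms and leaves the holomorphic solution
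\begin{equation}\label{particular}
\omega^{-1}\Big(u_1J+u\int_{z=0}\Big(J\,\frac{dz}{z}-ru_1\,ds\Big)\Big),\qquad J=\int_{z=0}ru\,ds .
\end{equation}
This proves~(2). By~(1), a single-valued solution is entire and vanishes at infinity, which proves~(3).
\end{proof}

For the rest of this section we also use the coordinates $t=9-s$ and $x=1/t$. In the coordinate $t$, the operator $\LL=-\DD$ is given by
\[
\LL Y=\frac{d}{dt}\Big(t(t-1)(t-9)\frac{dY}{dt}\Big)+(t-3)Y,
\]
and so
\begin{equation}\label{monomial}
\LL\,t^\rho=(\rho+1)^2t^{\rho+1}-(10\rho^2+10\rho+3)\,t^\rho+9\rho^2t^{\rho-1}.
\end{equation}

\subsection{The cube of Bessel's equation}
One computation yields both the denominators and the periods that we need. Let $\theta=\xi\,d/d\xi$, suppose that $\theta^2f=\xi f$, and put $\Phi=f^3$. Then
\begin{equation}\label{theta3}
\theta^2\Phi=6f(\theta f)^2+3\xi\Phi,\qquad \theta^3\Phi=6(\theta f)^3+7\xi\,\theta\Phi+3\xi\Phi .
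\end{equation}
Differentiating once more gives
\begin{equation}\label{cube}
\theta^4\Phi-\xi\,(10\theta^2+10\theta+3)\Phi+9\xi^2\Phi=0 .
\end{equation}
By polarization, any product of three solutions of $\theta^2f=\xi f$ satisfies~\eqref{cube}.

\begin{lemma}\label{frobenius}
At infinity, $\LL Y=0$ has a basis $A$, $A\log x+A_1$, where $A=x+O(x^2)$, the series $A/x$ has type~$0$, and the series $A_1/x$ has type~$1$.
\end{lemma}

\begin{proof}
Write $(1+\eps)_k=(1+\eps)\cdots(k+\eps)$, and let $I_\eps=\sum_{k\ge0}\xi^{k+\eps}/(1+\eps)_k^2$. Then $(\theta^2-\xi)I_\eps=\eps^2\xi^\eps$. Thus $I_0$ and $\partial_\eps I_\eps|_{\eps=0}$ solve $\theta^2f=\xi f$, and $I_0^2I_\eps$ solves~\eqref{cube} modulo~$\eps^2$. Since $I_0^2=\sum_k\binom{2k}{k}\xi^k/k!^2$, we have
\[
I_0^2I_\eps=\sum_{n\ge0}\frac{g_n(\eps)\,\xi^{n+\eps}}{(1+\eps)_n^2},
\qquad g_n(\eps)=\sum_{k=0}^n\binom{2k}{k}\binom{n+\eps}{k}^2 .
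\]
Put $\rho=n+\eps$ and $g_{-1}=0$. The coefficient of $\xi^{\rho+1}$ in~\eqref{cube} shows that
\[
(\rho+1)^2g_{n+1}-(10\rho^2+10\rho+3)\,g_n+9\rho^2g_{n-1}\equiv0\pmod{\eps^2}\qquad(n\ge0).
\]
By~\eqref{monomial}, this says that $\LL$ annihilates $\sum_ng_n(\eps)x^{n+1+\eps}$ modulo~$\eps^2$. We may therefore take $A=\sum_ng_n(0)x^{n+1}$ and $A_1=\sum_ng_n'(0)x^{n+1}$. Here $g_n(0)$ is an integer, and
\[
g_n'(0)=2\sum_{k=0}^n\binom{2k}{k}\binom nk^2\sum_{n-k<j\le n}\frac1j\ \in\ d_n^{-1}\Z .
\]
These coefficients grow at most exponentially, so both series converge near $x=0$.
\end{proof}

\subsection{The two periods}
For $x_1,x_2>0$, let
\[
\phi=(1+x_1+x_2)(1+x_1^{-1}+x_2^{-1})\ge9,
\]
and consider the \emph{sunrise integral}
\[
S(t)=\int_0^\infty\!\!\int_0^\infty\frac{1}{\phi-t}\,\frac{dx_1\,dx_2}{x_1x_2}=\sum_{n\ge0}\mu_nt^n,
\qquad \mu_n=\int_0^\infty\!\!\int_0^\infty\frac{1}{\phi^{n+1}}\,\frac{dx_1\,dx_2}{x_1x_2}.
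\]
The next lemma and its proof by Bessel moments are familiar from the theory of Feynman integrals~\cite{BBBG08,BV15}.

\begin{lemma}\label{sunrise}
The function $S$ is holomorphic for $|t|<9$, and
\[
S(0)=3L(2,\chip),\qquad S(1)=\tfrac32\zeta(2),\qquad \LL S=-6 .
\]
\end{lemma}

\begin{proof}
We have $x_1x_2\phi=(1+x_1+x_2)(x_1+x_2+x_1x_2)$. Integrating over $x_2$ gives
\[
S(0)=\int_0^\infty\frac{2\log(1+x_1)-\log x_1}{1+x_1+x_1^2}\,dx_1 .
\]
The term with $\log x_1$ contributes nothing, by the symmetry $x_1\mapsto1/x_1$. With $v=1/(1+x_1)$ we obtain
\[
S(0)=-2\int_0^1\frac{\log v\,dv}{1-v+v^2}=2\sum_{n\ge1}\frac{(-1)^{n-1}\chip(n)}{n^2}=3L(2,\chip).
\]
Since $0<\mu_n\le9^{-n}\mu_0$, the series for $S$ converges for $|t|<9$. In the same way, the identity $x_1x_2(\phi-1)=(1+x_1)(1+x_2)(x_1+x_2)$ gives
\[
S(1)=\int_0^\infty\frac{\log x_1}{x_1^2-1}\,dx_1=2\sum_{n\ge0}\frac1{(2n+1)^2}=\tfrac32\zeta(2).
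\]

Now consider the Bessel function $f(\xi)=\int_0^\infty e^{-v-\xi/v}\,dv/v$. Differentiating and substituting $v\mapsto\xi/v$, we find $\theta f=-\int_0^\infty e^{-v-\xi/v}\,dv$, and hence $\theta^2f=\xi f$. As $\xi\to\infty$, both $f$ and $\theta f$ decay faster than any power of~$\xi$. As $\xi\to0$, we have $\theta f\to-1$ and $f=O(|\log\xi|)$, so that $\theta^3(f^3)\to-6$ by~\eqref{theta3}. Write $f^3$ as a triple integral in the variables $v,vx_1,vx_2$. Integrating over $\xi$ and then over $v$ gives
\[
\int_0^\infty\xi^nf(\xi)^3\,d\xi=n!^2\mu_n .
\]
Finally, multiply~\eqref{cube} for $\Phi=f^3$ by $\xi^n\,d\xi/\xi$ and integrate by parts. The only boundary term occurs for $n=0$, where $\int_0^\infty\theta^4\Phi\,d\xi/\xi=6$. After division by $n!^2$, the result is
\[
n^2\mu_{n-1}-(10n^2+10n+3)\,\mu_n+9(n+1)^2\mu_{n+1}=
\begin{cases}-6,&n=0,\\ 0,&n\ge1,\end{cases}
\]
with $\mu_{-1}=0$. By~\eqref{monomial}, this is the equation $\LL S=-6$.
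\end{proof}

\subsection{Proof of Proposition~\ref{UH}}
For~(1), write $-A=\sum_{n\ge0}f_ns^{-n-1}$. Since $x=-s^{-1}/(1-9s^{-1})$, Lemma~\ref{frobenius} shows that $f_0=1$ and $f_n\in\Z$. From
\[
\DD\,s^\rho=(\rho+1)^2s^{\rho+1}-(17\rho^2+17\rho+6)\,s^\rho+72\rho^2s^{\rho-1}
\]
we see that the equations $\DD\sum f_ns^{-n-1}=0$ and $\DD\sum f_n(s/72)^n=0$ amount to the same recurrence,
\[
(n+1)^2f_{n+1}-(17n^2+17n+6)f_n+72n^2f_{n-1}=0 .
\]
So $U=\sum f_n(s/72)^n$ is a solution near $s=0$. It continues to $\C\smallsetminus[8,\infty)$, which is simply connected and contains no other singular point.

For~(2), apply~\eqref{particular} at infinity with $z=x$, $u=A$, and $u_1=A_1$. The leading terms give $\omega=-1$, and $r\,ds=-\beta\,dx/x$ with $\beta=b+c/(1-x)\in\Z[[x]]$. We obtain the solution
\[
Y_0=-A_1J-A\int_0(J+\beta A_1)\,\frac{dx}{x},\qquad J=-\int_0\beta A\,\frac{dx}{x},
\]
of $\DD Y_0=r$. The series $J$ has type~$1$. Hence $Y_0/x$ has type~$2$, and $Y_0=O(x^2)$.

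Both $Y_0$ and $A$ continue to the simply connected domain $\PP^1\smallsetminus[0,9]$. By Lemma~\ref{local}(2), there is a pair $(\lambda,\alpha)\ne(0,0)$ for which $Y=\lambda Y_0+\alpha A$ is holomorphic at $s=0$. The continuations of $Y$ to the interval $0<s<8$ from above and from below then agree near $0$, and therefore everywhere. Thus $Y$ is holomorphic outside the segment $s\in[8,9]$, which is the segment $t\in[0,1]$.

On the circle $|t|=2$, the function $S\,\LL Y-Y\LL S$ is the derivative of the single-valued function $t(t-1)(t-9)(S\,dY/dt-Y\,dS/dt)$. Moreover, $\LL Y=\lambda\,(b/t+c/(t-1))$ and $Y=\alpha/t+O(t^{-2})$. By Lemma~\ref{sunrise} and the relation~\eqref{relation},
\[
0=\frac1{2\pi\ii}\oint_{|t|=2}(S\,\LL Y-Y\LL S)\,dt=\lambda\big(bS(0)+cS(1)\big)+6\alpha=6(\alpha-\lambda a).
\]
So $\alpha=\lambda a$ and $\lambda\ne0$. We take $H=Y/\lambda=Y_0+aA$. Because $a$ is an integer, $H/x$ has type~$2$ as a series in~$x$. Hence $sH$ has type~$2$ as a series in~$1/s$.\qed

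\section{The kernel and its determinants}\label{sec:kernel}

\subsection{Definitions and basic properties}
Let $W=p\,(H'U-HU')$. It is holomorphic on $\C\smallsetminus[8,\infty)$, and it satisfies $W(0)=0$ and $W'=U\,\DD H-H\,\DD U=rU$. Define two triples of functions by
\[
(E_1,E_2,E_3)(s)=(pH',\,H,\,1)(s),\qquad (V_1,V_2,V_3)(y)=(U,\,-pU',\,-W)(72y).
\]
The $E_\nu$ are holomorphic on $\C\smallsetminus[8,9]$, and the $V_\nu$ on $\C\smallsetminus[1/9,\infty)$. Write
\[
E_\nu=\sum_{l\ge-1}e_{\nu,l}\,s^{-l},\qquad V_\nu=\sum_{l\ge0}v_{\nu,l}\,y^l
\]
for their expansions at $s=\infty$ and $y=0$. Coefficients outside these ranges are zero. We have $V_1\in\Z[[y]]$ by Proposition~\ref{UH}(1), and
\[
V_2=-(72y-8)(72y-9)\,y\,\frac{dV_1}{dy},\qquad \frac{dV_3}{dy}=\Big(\frac{8b}{1-8y}+\frac{9c}{1-9y}\Big)V_1 .
\]
Also, $e_{1,l}$ and $e_{2,l}$ are integer combinations of the $h_n$ with $n\le l+1$. Therefore
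\begin{equation}\label{coefficients}
d_{l+1}^2\,e_{\nu,l}\in\Z\quad(\nu=1,2,3),\qquad v_{1,l},\ v_{2,l},\ l\,v_{3,l}\in\Z,\qquad v_{3,0}=0 .
\end{equation}

\begin{df}
The \emph{kernel} $K$ and the functions $F_j$ are defined by
\[
K(s,y)=\frac{1}{s-72y}\sum_{\nu=1}^3E_\nu(s)V_\nu(y)=\sum_{j\ge0}F_j(s)\,y^j .
\]
For $i,j\ge0$, we let $M_{ij}$ be the coefficient of $s^{-i-1}$ in the expansion of $F_j$ at infinity.
\end{df}

Expanding $1/(s-72y)$ in a geometric series, we find
\begin{equation}\label{Fj}
F_j(s)=\sum_{\nu=1}^3\sum_{k=0}^{j}72^k\,v_{\nu,j-k}\,s^{-k-1}E_\nu(s),
\end{equation}
and hence
\begin{equation}\label{Mij}
M_{ij}=\sum_{\nu=1}^3\sum_{k=0}^{j}e_{\nu,i-k}\cdot72^k\,v_{\nu,j-k}\ \in\Q .
\end{equation}

\begin{lemma}\label{regular}
Each $F_j$ is holomorphic on $\PP^1\smallsetminus[8,9]$. Consequently, for any positively oriented simple loop $\Gamma$ around $[8,9]$,
\[
M_{ij}=\frac1{2\pi\ii}\oint_\Gamma s^iF_j(s)\,ds .
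\]
\end{lemma}

\begin{proof}
By~\eqref{Fj}, only the point $s=0$ needs attention. The numerator of $K$ is holomorphic near $(s,y)=(0,0)$, and it vanishes on the line $s=72y$ by the definition of~$W$. So $K$ is holomorphic near $(0,0)$, and $F_j$ is holomorphic at~$0$.
\end{proof}

\subsection{The zero estimate}
We next count the zeros and poles of a Wronskian. This is the standard method for Fuchsian equations; compare~\cite{Chu80,BB85}.

\begin{proposition}\label{rank}
For every $n\ge1$, the matrix $M=(M_{ij})_{0\le i<n+5,\ 0\le j<n}$ has rank~$n$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $\lambda_0,\ldots,\lambda_{n-1}\in\C$, not all zero, such that
\[
F=\sum_{j<n}\lambda_j\big(F_j-F_j(\infty)\big)
\]
vanishes to order at least $n+6$ at infinity. By~\eqref{Fj}, we can write
\[
F=\RR H+R_3,\qquad\text{where}\quad \RR Y=R_1\,pY'+R_2\,Y .
\]
Here the $R_\nu$ are polynomials in $1/s$ of degree at most $n$, and $R_1$ and $R_2$ have no constant term. Taking the largest $j$ with $\lambda_j\ne0$, and using $v_{1,0}=1$, we see that $R_1\ne0$.

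Complete $U$ to a basis $U,\widetilde U$ of solutions of $\DD Y=0$ near $s=1$, and put $G=\RR U$ and $\widetilde G=\RR\widetilde U$. Then
\[
G=\sum_{j<n}\lambda_j\,[y^j]\,\frac{p(s)U'(s)V_1(y)+U(s)V_2(y)}{s-72y}.
\]
This numerator also vanishes on the line $s=72y$. So $G$, like $F$, is holomorphic at $s=0$.

We claim that $F$, $G$, and $\widetilde G$ are linearly independent over~$\C$. Suppose that $\lambda F+\alpha G+\widetilde\alpha\widetilde G=0$, and let $Y=\lambda H+\alpha U+\widetilde\alpha\widetilde U$. Then $\DD Y=\lambda r$ and $\RR Y=-\lambda R_3$ are rational functions. So the difference $\delta$ of any two branches of $Y$ satisfies $\DD\delta=\RR\delta=0$. The common solutions of these two equations form a space which is stable under monodromy, and which has dimension at most one because $R_1\ne0$. Unipotent matrices act trivially on such a space. Hence $\delta$ is single-valued, and $\delta=0$ by Lemma~\ref{local}(3). Thus $Y$ is single-valued, and $Y=0$ by the same lemma. Since $r\ne0$, this forces $\lambda=0$, and then $\alpha=\widetilde\alpha=0$. The claim follows.

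The Wronskian $\Omega$ of $F,G,\widetilde G$ is therefore nonzero. Continuation along a loop adds to $F$ a linear combination of $G$ and $\widetilde G$, and it acts on $G,\widetilde G$ by a matrix of determinant one. So $\Omega$ is single-valued and holomorphic on $\C\smallsetminus\{0,8,9\}$. The derivation $d/ds$ lowers orders by at most one at a finite point, and raises them by at least one at infinity. Lemma~\ref{local}(1) now gives the following bounds.
\begin{itemize}
\item At $s=8$ and at $s=9$, all three functions have order at least $0$. So $\Omega$ has order at least~$-3$.
\item At $s=0$, the functions $F$ and $G$ are holomorphic, and $\widetilde G$ has order at least $-n$. So $\Omega$ has order at least~$-n-2$.
\item At $s=\infty$, the functions $G$ and $\widetilde G$ have order at least $0$, and $F$ has order at least $n+6$. So $\Omega$ has order at least~$n+9$.
\end{itemize}
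Thus $\Omega$ is a nonzero rational function whose divisor has degree at least
\[
-3-3-(n+2)+(n+9)=1,
\]
which is impossible.
\end{proof}

\begin{df}
For each $n\ge1$, we fix a nonzero $n\times n$ minor $\Delta_n\in\Q^\times$ of the matrix $M$ of Proposition~\ref{rank}.
\end{df}

\section{Denominator arithmetic}\label{sec:arith}

\subsection{The lower bound}
We clear denominators row by row, and then apply Lemma~\ref{detbound} at the primes $2$ and~$3$.

\begin{proposition}\label{lower}
We have $\displaystyle\liminf_{n\to\infty}|\Delta_n|^{4/n^2}\ge72^{2/3}e^{-5}$.
\end{proposition}

\begin{proof}
Let $j<n$. By~\eqref{coefficients}, the terms of~\eqref{Mij} with $\nu=1,2$ lie in $d_{i+1}^{-2}\Z$. Since $E_3=1$, the terms with $\nu=3$ add up to $72^iv_{3,j-i}$, which lies in $d_{n-i}^{-1}\Z$. So row $i$ of $M$ becomes integral after multiplication by $d_{i+1}d_{\max(i+1,n-i)}$. It follows that $D_n\Delta_n$ is a nonzero integer, where
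\[
D_n=\prod_{i=0}^{n+4}d_{i+1}\,d_{\max(i+1,\,n-i)} .
\]
By the prime number theorem,
\[
\log D_n=n^2\int_0^1\big(\tau+\max(\tau,1-\tau)\big)\,d\tau+o(n^2)=\tfrac54n^2+o(n^2).
\]

Let $\ell\in\{2,3\}$. We apply Lemma~\ref{detbound} to~\eqref{Mij}, with
\[
m=3,\qquad X_{i,\nu k}=e_{\nu,i-k},\qquad Z_{\nu k,j}=72^kv_{\nu,j-k},\qquad \gamma=|72|_\ell .
\]
Since $|d_N|_\ell\ge1/N$ for $N\ge1$, the bounds~\eqref{coefficients} allow us to take $\Lambda=(n+5)^2$. We obtain
\[
|\Delta_n|_\ell\le|72|_\ell^{\,n^2/6}\,e^{O(n\log n)} .
\]
Every nonzero integer $N$ satisfies $|N|\,|N|_2\,|N|_3\ge1$. Therefore
\[
D_n|\Delta_n|\ge|\Delta_n|_2^{-1}\,|\Delta_n|_3^{-1}\ge72^{n^2/6}\,e^{-O(n\log n)},
\]
and the proposition follows.
\end{proof}

\section{The archimedean estimate}\label{sec:arch}

\subsection{Choosing a coordinate}
To apply Lemma~\ref{detbound} over $\C$, we replace the geometric series by the generating function of the Chebyshev polynomials of the second kind for $[8,9]$:
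\begin{equation}\label{chebyshev}
\frac1{1-(4s-34)z+z^2}=\sum_{k\ge0}C_k(s)\,z^k .
\end{equation}
The recurrence $C_{k+1}=(4s-34)C_k-C_{k-1}$ shows that $C_k$ has leading term $4^ks^k$, and that its coefficients are at most $39^k$ in absolute value. For $s\in[8,9]$, the denominator in~\eqref{chebyshev} has no zero with $|z|<1$. By compactness and Cauchy's inequality, for every $\eta>1$ there is a neighborhood of $[8,9]$ on which
\begin{equation}\label{chebbound}
|C_k(s)|\ll_\eta\eta^k .
\end{equation}
We now introduce a variable $w$ by
\begin{equation}\label{coordinate}
y=\frac{4z}{1+34z+z^2},\qquad z=\frac{2w+w^2}{34}.
\end{equation}
Thus $y=\frac4{17}w+O(w^2)$. The first substitution is made so that
\begin{equation}\label{expansion}
\frac1{s-72y}=\frac{1+34z+z^2}{s}\sum_{k\ge0}C_k(72/s)\,z^k,
\end{equation}
as follows at once from~\eqref{chebyshev}. The second keeps $y$ away from the singularities of the~$V_\nu$.

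\begin{lemma}\label{disc}
For $|w|\le1$ we have $|z|\le3/34$ and $y\in\C\smallsetminus[1/9,\infty)$. Hence the functions $V_\nu(y(w))$ are holomorphic on a neighborhood of the closed unit disc.
\end{lemma}

\begin{proof}
The bound on $|z|$ is clear. Suppose that $y\in[1/9,\infty)\cup\{\infty\}$. Then $z\ne0$, and $z+1/z=4/y-34$ lies in $[-34,2]$. As $|z|<1$, this forces $z$ to be real with $z<-1/34$. So $(1+w)^2=1+34z$ is negative, and $1+w$ is nonzero and purely imaginary. This is impossible for $|w|\le1$.
\end{proof}

\subsection{The upper bound}
The function $E_3=1$ has no singularity on $[8,9]$, so this time only two terms of the kernel contribute.

\begin{proposition}\label{upper}
We have $\displaystyle\limsup_{n\to\infty}|\Delta_n|^{4/n^2}\le\frac{51}{512}$.
\end{proposition}

\begin{proof}
Define square matrices $P$ and $Q$, of sizes $n+5$ and $n$, by
\[
P_{il}=[s^l]\,C_i(s),\qquad Q_{lj}=[w^j]\,y(w)^l ,
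\]
with all indices starting at~$0$. They are triangular, with diagonal entries $4^i$ and $(4/17)^j$ respectively. We first bound the minors of $\widetilde M=PMQ$.

Fix $\eta>1$. The map $s\mapsto72/s$ preserves $[8,9]$. We can therefore choose a loop $\Gamma$ around $[8,9]$, with $0$ in its exterior, such that~\eqref{chebbound} holds at both $s$ and $72/s$ for all $s\in\Gamma$. By Lemma~\ref{regular} and~\eqref{expansion},
\[
\widetilde M_{ij}=\frac1{2\pi\ii}\oint_\Gamma C_i(s)\,[w^j]K(s,y(w))\,ds=\sum_{\nu=1}^3\sum_{k=0}^{n-1}X_{i,\nu k}Z_{\nu k,j},
\]
where
\[
\begin{aligned}
X_{i,\nu k}&=\frac1{2\pi\ii}\oint_\Gamma C_i(s)\,C_k(72/s)\,E_\nu(s)\,\frac{ds}{s},\\
Z_{\nu k,j}&=[w^j]\,\big((1+34z+z^2)\,z^k\,V_\nu(y)\big).
\end{aligned}
\]
The terms with $k\ge n$ are absent because $z^k=O(w^k)$. Cauchy's theorem gives $X_{i,3k}=0$. The bound~\eqref{chebbound} gives $|X_{i,\nu k}|\ll_\eta\eta^{2n}$. Lemma~\ref{disc} and Cauchy's inequality on $|w|=1$ give $|Z_{\nu k,j}|\ll(3/34)^k$. So Lemma~\ref{detbound} applies with $m=2$, $\gamma=3/34$, and $\Lambda\ll_\eta\eta^{2n}$. Since $\eta>1$ was arbitrary, all the $n\times n$ minors of $\widetilde M$ are bounded in absolute value by
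\begin{equation}\label{minors}
(3/34)^{n^2/4}\,e^{o(n^2)} .
\end{equation}

It remains to return to $\Delta_n$. Let $B$ be the $(n+5)\times5$ matrix whose columns are the standard basis vectors indexed by the five rows omitted from~$\Delta_n$. Then $\det(M\mid B)=\pm\Delta_n$, and so
\[
\det(\widetilde M\mid PB)=\pm\det P\cdot\det Q\cdot\Delta_n=\pm(16/17)^{n^2/2}\,e^{O(n)}\,\Delta_n .
\]
The entries of $PB$ are at most $39^{n+4}$ in absolute value. Laplace expansion along these five columns shows that the left-hand side also satisfies the bound~\eqref{minors}. Hence
\[
\limsup_{n\to\infty}|\Delta_n|^{4/n^2}\le\Big(\frac{17}{16}\Big)^2\cdot\frac3{34}=\frac{51}{512}.\qedhere
\]
\end{proof}

\section{Proof of the linear independence}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{mainA}]
A nontrivial linear relation over $\Q$ among $1$, $\zeta(2)$, and $L(2,\chip)$ can be scaled to the form~\eqref{relation}. Proposition~\ref{rank} then supplies the nonzero determinants $\Delta_n$, and Propositions~\ref{lower} and~\ref{upper} together give $72^{2/3}e^{-5}\le51/512$. But $72^2>17^3$ and $e^5<150$, so
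\[
72^{2/3}e^{-5}>\frac{17}{150}>\frac19>\frac1{10}>\frac{51}{512}.
\]
This contradiction proves the theorem.
\end{proof}

\end{document}
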